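\documentclass[onecolumn,pra,nofootinbib,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wns}{w_{\mathrm{ns}}}
\newcommand{\whr}{w_{\mathrm{hr}}}
\newcommand{\wsub}{w_{\mathrm{sub}}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{The exact rate of non-signalling parallel repetition using ordered strategies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a game $G$ is played $n$ times in parallel, how likely are non-signalling players to win at least a fraction $t$ of the games? Known threshold theorems bound this probability from above, but do not identify its rate of decay. We determine the rate for every game, every number $m$ of players and every threshold, with no assumption on the distribution of the questions. The probability is at most $e^{-nE_G(t)}$ for all $n$, and this bound is attained up to a polynomial factor. Here $E_G(t)$ is the value of an explicit convex program over a single copy of the game. From the formula we obtain the exact threshold at which exponential decay begins. We also show that the probability of exceeding the sub-non-signalling value by $\beta$ is at most $\exp[-n\beta^2/(2N-2)]$, where $N=\binom{m}{\lfloor m/2\rfloor}$, and that the constant $2N-2$ is optimal for every $m$. The proofs rest on a construction which merges strategies that signal in one direction only, one for each ordering of the players, into a single non-signalling strategy.
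\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsubsection{Multiplayer games and threshold theorems}

A multiplayer game tests what separated parties can achieve together. A referee draws a tuple of questions, hands one to each of $m$ players, and decides from their answers whether they have won. Bell experiments and multi-prover interactive proofs both have this form. A very weak assumption on the players is that they are non-signalling: the distribution of the answers of any group must not change when the questions of the other players are changed. Bounds proven under this assumption apply to classical and quantum players as well. We write $\wns$ for the best winning probability of non-signalling players in a game $G$.

In the repeated game $G^n$ the referee draws $n$ independent tuples of questions and sends them all at once. Let $\wns(G^n,t)$ be the largest probability with which non-signalling players win at least $tn$ of the $n$ games. A threshold theorem is an upper bound on this quantity, and the case $t=1$ is the parallel repetition problem.

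If the players treat the games independently, the Chernoff bound settles the matter: it holds for every $n$, and its exponent is exact. The players may, however, correlate their answers across the games, and this is known to change the exponent~\cite{KR}. Our aim is a bound with the same two properties which covers all non-signalling strategies.

\subsubsection{Related work}

Exponential decay for two classical players is due to Raz~\cite{Raz}, and the corresponding threshold theorem to Rao~\cite{Rao}. Exponential decay has recently been established for any number of classical players (see the exposition~\cite{Mittal}), and threshold theorems are now available for two entangled players~\cite{OpenAI,Jain}. These results do not give exact rates, and they do not apply to non-signalling players.

The two-player non-signalling case was treated by Holenstein~\cite{Hol}. Buhrman, Fehr and Schaffner~\cite{BFS} obtained a threshold theorem for any number of players in complete-support games, where every combination of questions may be asked. Our starting point is the theorem of Arnon-Friedman, Renner and Vidick~\cite{ARV}. Using a de Finetti reduction they showed that, for complete-support games and for two-player games,
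\begin{equation}\label{eq:ARV}
 \wns(G^n,\wns+\beta)\le \mathrm{poly}(n)\,\exp\left[-\mathcal{C}(G)\,n\beta^2\right]
\end{equation}
once $n$ is large enough. For other games they had to alter the repetition procedure.

Lancien and Winter~\cite{LW} removed the polynomial factor and introduced the sub-non-signalling value $\wsub\ge\wns$, which equals $\wns$ for two players. For every game they proved
\begin{equation}\label{eq:LW}
 \wns(G^n,\wsub+\beta)\le\exp\left[-\frac{n\beta^2}{5(2^{m+1}-3)^2}\right],
\end{equation}
even when the players of $G^n$ are only sub-non-signalling. For $m=2$ they obtained $\exp[-n\beta^2/33]$. Tyagi and Watanabe~\cite{TW} then gave an information-theoretic proof of a bound of this type, by a change of measure.

Holmgren and Yang~\cite{HY} showed that \eqref{eq:ARV} fails for general games. They found a three-player game whose value stays at $2/3$ under repetition, and proved that $\wns(G^n,1)$ decays exponentially if $\wsub<1$ and is bounded away from zero otherwise. They also introduced the honest-referee value $\whr$, for which the non-signalling conditions are imposed only on questions that can be asked. Holden and Kalai~\cite{HK} proved that $\wsub\ge1-2^{-cm^2}$ implies $\wns\ge2^{-dm^2}$, for some constants $c$ and $d$.

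Exact rates have been found for special families, such as the channel games of~\cite{LSSD}. To our knowledge, no formula for the rate of a general game was known, even for two players and $t=1$.

\subsubsection{Ordered strategies in the context of parallel repetition}

The proofs in~\cite{ARV,LW,TW} split the players into two groups and measure the signalling from one group to the other. With three or more players this can give the wrong exponent (Appendix~\ref{app:sub} has an example). The reason is that the costs of signalling across nested splits add up.

We therefore line the players up, and let each one see the questions and answers of those who came before. We call the resulting strategies \emph{ordered}. A strategy is non-signalling precisely when it is ordered with respect to every ordering. It turns out that the orderings can be analysed separately, and that the most restrictive one determines the exponent.

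\subsection{Results and contributions}

Let $\mu$ be the distribution of the questions in $G$, and let $\cQ$ and $\cA$ be the sets of tuples of questions and answers. Let $T$ be a joint distribution of questions $Q=(Q^1,\dots,Q^m)$ and answers $A=(A^1,\dots,A^m)$ in one game, and let $w(T)$ be the probability under $T$ that the answers win. For an ordering $\pi$ of the players write $\pi_k=\{\pi(1),\dots,\pi(k)\}$ and define
\begin{equation}\label{eq:cost}
 S_\pi(T)=D(T_Q\|\mu)+\sum_{k=2}^{m} I_T\big(A^{\pi_{k-1}}:Q^{\pi(k)}\,\big|\,Q^{\pi_{k-1}}\big)\;,
 \qquad S(T)=\max_\pi S_\pi(T)\;.
\end{equation}
Here $D$ is the relative entropy and $I$ is the conditional mutual information, both in nats. The sum is a directed information~\cite{Massey} from earlier answers to later questions. We call $S(T)$ the \emph{signalling cost} of $T$, and set
\begin{equation}\label{eq:rate}
 E_G(t)=\min\{S(T)\;:\;w(T)\ge t\}\;.
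\end{equation}
This is a convex program which involves only one copy of $G$. Our main result is that its value is the rate of the repeated game.

\begin{thm}\label{thm:main}
For every game $G$ and every $t\in[0,1]$ there is a constant $C(G,t)>0$ such that, for all $n\ge1$,
\[
 \frac{C(G,t)}{(n+1)^{|\cQ||\cA|}}\;e^{-nE_G(t)}\;\le\;\wns(G^n,t)\;\le\;e^{-nE_G(t)}\;.
\]
\end{thm}

Unlike \eqref{eq:ARV}, the upper bound has no prefactor, no condition on $n$ and no condition on the game. The lower bound shows that its exponent cannot be improved for any game or any threshold. The next theorem says where the exponent becomes positive.

\begin{thm}\label{thm:location}
Let $G$ be any game.
\begin{enumerate}
 \item If $t<\whr$ then $\liminf_{n}\wns(G^n,t)\ge 1/m!$.
 \item There is a constant $\Lambda(G)$, obtained from a linear program, such that $E_G(\whr+\beta)\ge 2\beta^2/\Lambda(G)^2$ for all $0<\beta\le1-\whr$.
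\end{enumerate}
\end{thm}

Thus a bound of the form \eqref{eq:ARV} holds for all $\beta>0$ if and only if $\wns=\whr$. This extends the dichotomy of~\cite{HY} to thresholds below $1$. It also gives exponential decay between $\whr$ and $\wsub$, where \eqref{eq:LW} says nothing.

The constant $\Lambda(G)$ depends on the game. Above $\wsub$ there is a constant which depends only on the number of players, and we find its optimal value.

\begin{thm}\label{thm:universal}
Let $m\ge2$ and $N=\binom{m}{\lfloor m/2\rfloor}$. For every $m$-player game, every $0<\beta\le 1-\wsub$ and every $n\geq 1$,
\begin{equation}\label{eq:universal}
 \wns(G^n,\wsub+\beta)\le\exp\left[-\frac{n\beta^2}{2(N-1)}\right].
\end{equation}
Conversely, for every $\gamma>\frac{1}{2(N-1)}$ there are an $m$-player complete-support game with $\wns=\wsub$ and a $\beta>0$ such that $\wns(G^n,\wsub+\beta)>e^{-\gamma n\beta^2}$ for all large $n$.
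\end{thm}

For two players the optimal bound is therefore $\wns(G^n,\wns+\beta)\le e^{-n\beta^2/2}$, in place of $e^{-n\beta^2/33}$. For three players the denominator in \eqref{eq:LW} drops from $845$ to $4$. In general it drops from order $4^m$ to order $2^m/\sqrt m$, and this exponential dependence on $m$ is unavoidable.

Our construction also improves the conversion of~\cite{HK}, which concerns a single game.

\begin{thm}\label{thm:conversion}
If an $m$-player game has $\wsub\ge1-\delta$, then $\wns\ge(1-m2^m\delta)/m!$.
\end{thm}

A loss of $m^{-O(m)}$ was obtained in~\cite{HK} under the additional assumption that the sub-non-signalling strategy is nearly normalised on \emph{every} question. Theorem~\ref{thm:conversion} implies that non-signalling proof systems with negligible errors and $O(\log \ell/\log\log \ell)$ provers, on inputs of length $\ell$, decide only languages in PSPACE (Corollary~\ref{cor:pspace}). The bound stated in~\cite{HK} is $O(\sqrt{\log \ell})$ provers.

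\subsection{Proof idea and techniques}

\subsubsection{Bounding the winning probability}

Condition the repeated game on the event that the threshold is reached. If this event has probability $p$, the conditioned distribution has relative entropy $\ln(1/p)$ with respect to the original one. We show that $S_\pi$ is the smallest relative entropy with respect to a $\pi$-ordered strategy, and that it is superadditive over the $n$ games. Together these facts give $\ln(1/p)\ge nE_G(t)$.

This argument goes back to Csisz\'ar~\cite{Csiszar}, and it was brought to non-signalling games by Tyagi and Watanabe~\cite{TW}, who used costs attached to splits into two groups. For two players those costs agree with ours, so in that case the upper bound of Theorem~\ref{thm:main} is essentially theirs. What is new in this half of the proof is the cost \eqref{eq:cost} for three or more players.

\subsubsection{Attaining the bound}

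Fix an optimal $T$. For each $\pi$ there is an ordered strategy $O_\pi$ whose independent repetition produces data that look like $T$ with probability about $e^{-nS_\pi(T)}$. These strategies may all be signalling, each in its own direction. The key step is to show that their pointwise minimum, divided by $m!$, lies below a strategy which is exactly non-signalling. The factor $m!$ does not depend on the alphabets, so it is paid once and not once per game. Taking the minimum of the strategies gives the maximum over $\pi$ in \eqref{eq:cost}.

Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:cost} develops the signalling cost. The construction just described is in Section~\ref{sec:merge}. Section~\ref{sec:threshold} proves Theorems~\ref{thm:main} and~\ref{thm:location} and the bound \eqref{eq:universal}, and Section~\ref{sec:conclusions} lists open questions. The optimality of \eqref{eq:universal} is proven in Appendix~\ref{app:optimal}, sub-non-signalling players are treated in Appendix~\ref{app:sub}, and Theorem~\ref{thm:conversion} is proven in Appendix~\ref{app:conversion}.

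\section{Preliminaries}\label{sec:prelim}

\subsection{Games and strategies}

An $m$-player game $G=(\cQ,\cA,\mu,R)$ consists of finite sets $\cQ=\cQ^1\times\dots\times\cQ^m$ and $\cA=\cA^1\times\dots\times\cA^m$, a distribution $\mu$ on $\cQ$, and a predicate $R:\cQ\times\cA\to\{0,1\}$. It has complete support if $\supp\mu=\cQ$. Let $\cZ=\supp\mu\times\cA$, and let $\cP$ be the set of distributions on $\cZ$. The minimum in \eqref{eq:rate} is over $\cP$. We exclude the trivial case in which $R$ vanishes on $\cZ$, so that \eqref{eq:rate} is always feasible.

Superscripts refer to players and subscripts to repetitions. For $J\subseteq[m]=\{1,\dots,m\}$ we write $q^J=(q^i)_{i\in J}$, $\bar J=[m]\setminus J$ and $J+i=J\cup\{i\}$. A strategy is a conditional distribution $O(a|q)$, defined for all $q\in\cQ$. Omitted answers are summed over, so $O(a^J|q)=\sum_{a^{\bar J}}O(a|q)$. We write $\mu O$ for the function $\mu(q)O(a|q)$. The winning probability of $O$ is $w(\mu O)$, where $w(T)=\sum_{z}R(z)T(z)$.

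\begin{defn}[Classes of strategies]
A strategy $O$ is \emph{non-signalling} if, for every $J$, the marginal $O(a^J|q)$ depends on $q$ only through $q^J$. It is \emph{honest-referee non-signalling}~\cite{HY} if this holds as $q$ ranges over $\supp\mu$. A function $F(a|q)\ge0$ is a \emph{sub-non-signalling strategy}~\cite{LW} if for every $J$ there is a conditional distribution $M_J$ with $F(a^J|q)\le M_J(a^J|q^J)$ for all $a^J$ and $q$.
\end{defn}

The best winning probabilities in the three classes are $\wns\le\whr\le\wsub$. The first two agree for complete-support games, and all three agree for two players~\cite{Ito,LW}.

We regard $G^n$ as an $m$-player game with question distribution $\mu^{\otimes n}$, in which player $i$ receives $\vec q^{\,i}=(q^i_1,\dots,q^i_n)$. No condition is imposed between different repetitions.

\subsection{Entropies and empirical distributions}

We write $x_+=\max(x,0)$, and $\Delta(T,V)=\sum_z(T(z)-V(z))_+$ for the total variation distance. The following standard facts can be found in~\cite{CT}: the chain rule and the data processing inequality for $D$, the subadditivity and concavity of the conditional entropy $H$, and Pinsker's inequality $\Delta(T,V)\le\sqrt{D(T\|V)/2}$.

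A run of $G^n$ produces data $\vec z=((q_1,a_1),\dots,(q_n,a_n))\in\cZ^n$. Its empirical distribution is denoted by $\hat T\in\cP$, and the fraction of games won is $w(\hat T)$. The possible values of $\hat T$ are called $n$-types.

\begin{lemma}[Method of types, \cite{CT} Section 11.1]\label{lem:types}
Let $U$ be an $n$-type. At least $(n+1)^{-|\cZ|}e^{nH(U)}$ sequences $\vec z$ have empirical distribution $U$. Each of them satisfies $V^{\otimes n}(\vec z)=e^{-n(H(U)+D(U\|V))}$ for every $V\in\cP$.
\end{lemma}

\section{Quantifying signalling}\label{sec:cost}

\subsection{Ordered strategies}

\begin{defn}[Ordered strategy]
A strategy $O$ is \emph{$\pi$-ordered} if, for every $k$, the marginal $O(a^{\pi_k}|q)$ depends on $q$ only through $q^{\pi_k}$.
\end{defn}

Put $\pi_0=\emptyset$. Taking ratios of consecutive marginals shows that the $\pi$-ordered strategies are exactly the products
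\begin{equation}\label{eq:factor}
 O(a|q)=\prod_{k=1}^m O_k\big(a^{\pi(k)}\,\big|\,q^{\pi_k},a^{\pi_{k-1}}\big)
\end{equation}
of conditional distributions. A non-signalling strategy is $\pi$-ordered for every $\pi$. If $O$ is $\pi$-ordered for $G$, then $O^{\otimes n}$ is $\pi$-ordered for $G^n$.

Every $T\in\cP$ defines a $\pi$-ordered strategy
\[
 O^T_\pi(a|q)=\prod_{k=1}^m T\big(a^{\pi(k)}\,\big|\,q^{\pi_k},a^{\pi_{k-1}}\big)\;,
\]
where a factor is taken to be uniform if the conditioning event has probability zero.

\subsection{Signalling cost}

For $T\in\cP$, $J\subseteq[m]$ and $i\notin J$, consider the following two distributions of $(q^{J+i},a^J)$ and their relative entropy:
\[
 T_{J,i}=T(q^{J+i},a^J)\;,\qquad T'_{J,i}=T(q^J,a^J)\,\mu(q^i|q^J)\;,\qquad c_{J,i}(T)=D(T_{J,i}\|T'_{J,i})\ge0\;.
\]
Expanding the logarithm gives $c_{J,i}(T)=-\mathbb{E}_T\ln\mu(Q^i|Q^J)-H_T(Q^i|Q^JA^J)$. We also have $D(T_Q\|\mu)=-\mathbb{E}_T\ln\mu(Q)-\sum_kH_T(Q^{\pi(k)}|Q^{\pi_{k-1}})$. Hence \eqref{eq:cost} has two further forms:
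\begin{align}
 S_\pi(T)&=-\mathbb{E}_T\ln\mu(Q)-\sum_{k=1}^mH_T\big(Q^{\pi(k)}\,\big|\,Q^{\pi_{k-1}}A^{\pi_{k-1}}\big)\label{eq:entropy}\\
 &=\sum_{k=1}^m c_{\pi_{k-1},\pi(k)}(T)\;.\label{eq:path}
\end{align}
By \eqref{eq:entropy}, $S$ is continuous and convex on $\cP$, so the minimum in \eqref{eq:rate} is attained. By \eqref{eq:path}, $S(T)$ is the length of the longest increasing path from $\emptyset$ to $[m]$, when the edge from $J$ to $J+i$ has length $c_{J,i}(T)$. In particular $c_{J,i}(T)\le S(T)$ for each of the $m2^{m-1}$ edges.

\begin{lemma}[Closest ordered strategy]\label{lem:projection}
For every $T\in\cP$ and every $\pi$-ordered strategy $O$ we have $D(T\|\mu O)\ge S_\pi(T)$, with equality for $O=O_\pi^T$. Moreover, on the support of $T$,
\begin{equation}\label{eq:ratio}
 \frac{\mu O^T_\pi}{T}=\prod_{k=1}^m\frac{T'_{\pi_{k-1},\pi(k)}}{T_{\pi_{k-1},\pi(k)}}\;.
\end{equation}
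\end{lemma}

\begin{proof}
Relabel the players so that $\pi$ is the identity, and reveal the variables in the order $q^1,a^1,q^2,a^2,\dots$. On the support of $T$, using \eqref{eq:factor},
\[
 T=\prod_kT(q^k|q^{<k},a^{<k})\,T(a^k|q^{\le k},a^{<k})\;,\qquad
 \mu O=\prod_k\mu(q^k|q^{<k})\,O_k(a^k|q^{\le k},a^{<k})\;.
\]
By \eqref{eq:path} it follows that
\[
 D(T\|\mu O)=S_\pi(T)+\sum_k\mathbb{E}_T\ln\frac{T(A^k|Q^{\le k},A^{<k})}{O_k(A^k|Q^{\le k},A^{<k})}\;.
\]
Each term of the last sum is a conditional relative entropy and is therefore non-negative. For $O=O^T_\pi$ the answer factors cancel, which gives both the equality and \eqref{eq:ratio}.
\end{proof}

\begin{lemma}[Zero cost]\label{lem:zero}
$S(T)=0$ if and only if $T=\mu O$ for an honest-referee non-signalling strategy $O$. In this case $\mu O_\pi^T=T$ for all $\pi$.
\end{lemma}

\begin{proof}
If $T=\mu O$ for such an $O$, then $T_Q=\mu$ and every $A^J$ is independent of $Q$ given $Q^J$. All terms of \eqref{eq:cost} then vanish. Conversely, if $S(T)=0$ then $T=\mu O^T_\pi$ for all $\pi$, by Lemma~\ref{lem:projection}. The strategies $O_\pi^T$ therefore agree on $\supp\mu$. Every $J$ equals $\pi_k$ for some $\pi$ and $k$, so each of these strategies is honest-referee non-signalling.
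\end{proof}

For a distribution $\mathbf T$ on $\cZ^n$, let $S^{(n)}_\pi(\mathbf T)$ denote the cost in the game $G^n$.

\begin{lemma}[Superadditivity]\label{lem:super}
Let $\bar T\in\cP$ be the average of the $n$ one-game marginals of $\mathbf T$. Then $S^{(n)}_\pi(\mathbf T)\ge nS_\pi(\bar T)$.
\end{lemma}

\begin{proof}
We use \eqref{eq:entropy}. Its first term satisfies $\mathbb{E}_{\mathbf T}\ln\mu^{\otimes n}(\vec Q)=n\,\mathbb{E}_{\bar T}\ln\mu(Q)$. For the other terms, subadditivity and then concavity give
\[
 H_{\mathbf T}\big(\vec Q^{i}\big|\vec Q^{J}\vec A^{J}\big)\le\sum_{r=1}^nH_{\mathbf T}\big(Q_r^{i}\big|Q_r^{J}A_r^{J}\big)\le nH_{\bar T}\big(Q^i\big|Q^JA^J\big)\;.\qedhere
\]
\end{proof}

\section{Using ordered strategies}\label{sec:merge}

We now turn a family of ordered strategies into a non-signalling one. For two players this can be done with no loss~\cite{Ito,LW}. For more players, the idea of letting players abort, at a price that depends only on $m$, appears in the conversions of~\cite{HY,HK}. Those start from strategies which are normalised, or nearly so, on the questions of the game. The function to be completed here will have exponentially small weight, so we need a pointwise statement.

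\begin{lemma}[Merging lemma]\label{lem:merge}
For every ordering $\pi$ let $O_\pi$ be a $\pi$-ordered strategy. There is a non-signalling strategy $P$ such that
\[
 \forall a,q\qquad P(a|q)\ge\frac1{m!}\min_\pi O_\pi(a|q)\;.
\]
\end{lemma}

\begin{proof}
Each player is given an additional answer $\bot$. We first prescribe, for every set $J$, the probability that its members give proper answers $a^J$. We then recover a strategy by inclusion and exclusion.

\emph{The marginals.} Define functions $F_J(a^J|q^J)\ge0$ by downward recursion:
\[
 F_{[m]}=\min_\pi O_\pi\;,\qquad
 F_J(a^J|q^J)=\sum_{i\notin J}\max_{q^i}\sum_{a^i}F_{J+i}(a^{J+i}|q^{J+i})\;.
\]
We claim that for every ordering $\sigma$ of $J$,
\begin{equation}\label{eq:claim}
 F_J(a^J|q^J)\le\sum_{\pi\text{ beginning with }\sigma}O_\pi(a^J|q^J)\;.
\end{equation}
The marginals on the right are well defined because $O_\pi$ is $\pi$-ordered. For $J=[m]$ the claim is immediate. For smaller $J$ and $i\notin J$, apply the claim to $J+i$ with the ordering $(\sigma,i)$ and sum over $a^i$. This bounds $\sum_{a^i}F_{J+i}$ by the sum of $O_\pi(a^J|q^J)$ over all $\pi$ beginning with $(\sigma,i)$, which does not depend on $q^i$. Maximising over $q^i$ and summing over $i$ proves \eqref{eq:claim}.

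In particular $F_\emptyset\le m!$, and we now increase $F_\emptyset$ to exactly $m!$. For all $K\subseteq[m]$, $a^K$ and $q$ we have
\begin{equation}\label{eq:nested}
 \sum_{i\notin K}F_{K+i}(a^K|q^{K+i})\le F_K(a^K|q^K)\;,
\end{equation}
where, as usual, omitted answers are summed over.

\emph{The strategy.} For $J\subseteq B\subseteq[m]$ put
\[
 P_B(a^J,\bot^{B\setminus J}|q^B)=\frac1{m!}\sum_{K:\,J\subseteq K\subseteq B}(-1)^{|K\setminus J|}F_K(a^J|q^K)\;.
\]
We show that $P_{[m]}$ is a non-signalling strategy with marginals $P_B$.

To see that it is non-negative, fix $J$, $a^J$ and $q$. Let $u_r\geq 0$ be the sum of $F_K(a^J|q^K)$ over all $K\supseteq J$ with $|K\setminus J|=r$. Sum \eqref{eq:nested} over these $K$ and over $a^{K\setminus J}$. Each set with $r+1$ elements outside $J$ then occurs $r+1$ times on the left, so $(r+1)u_{r+1}\le u_r$. The sequence $u_r$ is thus non-increasing, and $m!\,P_{[m]}=u_0-u_1+u_2-\dots\ge0$.

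To compute the marginals, let $i\in B$ and $J\subseteq B\setminus\{i\}$. By definition,
\[
 \sum_{a^i\in\cA^i}P_B(a^{J+i},\bot^{B\setminus(J+i)}|q^B)=-\frac1{m!}\sum_{K:\,J+i\subseteq K\subseteq B}(-1)^{|K\setminus J|}F_K(a^J|q^K)\;.
\]
Adding $P_B(a^J,\bot^{B\setminus J}|q^B)$ cancels exactly the terms with $i\in K$. Hence summing $P_B$ over all outputs of player $i$ gives $P_{B\setminus\{i\}}$. By iteration, the marginal of $P_{[m]}$ on $B$ is $P_B$, which depends only on $q^B$. The total weight is $P_\emptyset=F_\emptyset/m!=1$.

On tuples without $\bot$ we have $P_{[m]}=F_{[m]}/m!$. Finally, let each player replace $\bot$ by a fixed proper answer. This local operation preserves the non-signalling conditions and can only increase the probability of each $a\in\cA$.
\end{proof}

Applying the lemma in the game $G^n$ to the strategies $(O^T_\pi)^{\otimes n}$ gives the form we need.

\begin{cor}\label{cor:merge}
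For every $T\in\cP$ and every $n$ there is a non-signalling strategy $P$ for $G^n$ with
\[
 \mu^{\otimes n}P\ge\frac1{m!}\min_\pi\,(\mu O_\pi^T)^{\otimes n}\;.
\]
\end{cor}

\section{Threshold theorem}\label{sec:threshold}

The next two lemmas bound the distribution of the empirical distribution $\hat T$ from the two sides. Theorem~\ref{thm:main} follows from them, and the other bounds follow by estimating $E_G(t)$.

\begin{lemma}[Upper bound]\label{lem:upper}
For every non-signalling strategy $P$ for $G^n$ and every convex set $\Gamma\subseteq\cP$,
\[
 \Pr\big[\hat T\in\Gamma\big]\le\exp\Big[-n\inf_{T\in\Gamma}S(T)\Big]\;.
\]
\end{lemma}

\begin{proof}
Let $p$ be the probability on the left, and assume $p>0$. Let $\mathbf T$ be $\mu^{\otimes n}P$ conditioned on $\hat T\in\Gamma$. Its average marginal is $\bar T=\mathbb{E}_{\mathbf T}\hat T$, which lies in $\Gamma$ by convexity. For every $\pi$ the strategy $P$ is $\pi$-ordered, so Lemma~\ref{lem:projection} (for $G^n$) and Lemma~\ref{lem:super} give
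\[
 \ln(1/p)=D(\mathbf T\|\mu^{\otimes n}P)\ge S^{(n)}_\pi(\mathbf T)\ge nS_\pi(\bar T)\;.
\]
As $\bar T$ does not depend on $\pi$, we conclude that $\ln(1/p)\ge nS(\bar T)$.
\end{proof}

\begin{lemma}[Lower bound]\label{lem:lower}
For every $T\in\cP$ there is a non-signalling strategy for $G^n$ under which every $n$-type $U$ satisfies
\[
 \Pr\big[\hat T=U\big]\ge\frac{1}{m!\,(n+1)^{|\cZ|}}\exp\Big[-n\max_\pi D(U\|\mu O_\pi^T)\Big]\;.
\]
\end{lemma}

\begin{proof}
Sum the inequality of Corollary~\ref{cor:merge} over the sequences with empirical distribution $U$, and apply Lemma~\ref{lem:types}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Lemma~\ref{lem:upper} with $\Gamma=\{T:w(T)\ge t\}$.

For the lower bound let $T$ attain \eqref{eq:rate} and put $V_\pi=\mu O^T_\pi$. By Lemma~\ref{lem:projection}, $D(T\|V_\pi)\le E_G(t)<\infty$, so $V_\pi>0$ on the support of $T$.

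We round $T$ to an $n$-type $U$. The fractional parts of the numbers $nT(z)$ add up to an integer $d$. Round $d$ of the non-integer numbers up and the others down, giving priority to winning pairs $z$ when rounding up. Then either no winning pair is rounded down or no losing pair is rounded up, and in both cases $w(U)\ge w(T)\ge t$. Also $\supp U\subseteq\supp T$, and $|U(z)-T(z)|\le1/n$ for all $z$.

From $\ln x\le x-1$ we get $D(U\|T)\le\sum_z(U(z)-T(z))^2/T(z)$, where here and below the sums run over $\supp T$. Therefore
\[
 nD(U\|V_\pi)=nD(U\|T)+n\sum_zU(z)\ln\frac{T(z)}{V_\pi(z)}
 \le nE_G(t)+\sum_z\left(\frac1{T(z)}+\left|\ln\frac{T(z)}{V_\pi(z)}\right|\right).
\]
The last sum does not depend on $n$. If $c$ is its maximum over $\pi$, then Lemma~\ref{lem:lower} gives the claim with $C(G,t)=e^{-c}/m!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:location}]
For the first part, Lemma~\ref{lem:zero} provides a $T$ with $w(T)=\whr$ and $\mu O_\pi^T=T$ for all $\pi$. Corollary~\ref{cor:merge} then gives a non-signalling $P$ with $\mu^{\otimes n}P\ge T^{\otimes n}/m!$. By the law of large numbers, the probability under $T^{\otimes n}$ that $w(\hat T)\ge t$ tends to $1$.

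For the second part we use linear programming duality, as do~\cite{BFS,ARV}. By \eqref{eq:path}, $S(T)=0$ is equivalent to the equations $T_{J,i}=T'_{J,i}$ for all $J$ and $i\notin J$, and these are linear in $T$. By Lemma~\ref{lem:zero}, $\whr$ is the maximum of $w(T)$ over $T\in\cP$ subject to these equations. An optimal dual solution consists of functions $y_{J,i}(q^{J+i},a^J)$ such that
\[
 \forall\, T\in\cP\qquad w(T)\le\whr+\sum_{J,i}\big\langle y_{J,i},\,T_{J,i}-T'_{J,i}\big\rangle\;.
\]
Let $\Lambda(G)=\sum_{J,i}(\max y_{J,i}-\min y_{J,i})$. Pinsker's inequality gives $\Delta(T_{J,i},T'_{J,i})\le\sqrt{c_{J,i}(T)/2}\le\sqrt{S(T)/2}$. Hence $w(T)\le\whr+\Lambda(G)\sqrt{S(T)/2}$ for all $T\in\cP$, which is the claim.
\end{proof}

Theorem~\ref{thm:universal} needs one more estimate. Applying Pinsker's inequality to each of $N$ distributions would lose a factor of order $N$. The loss is only of order $\sqrt N$, because the events that matter are disjoint and Pinsker's inequality improves for small events (see~\cite{OW} for refinements of this kind).

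\begin{lemma}[Overlap lemma]\label{lem:overlap}
Let $N\ge2$, and let $T,V_1,\dots,V_N\in\cP$ satisfy $D(T\|V_l)\le s<\infty$ for all $l$. Then
\[
 w\big(\min_lV_l\big)\ge w(T)-\sqrt{2(N-1)s}\;.
\]
\end{lemma}

\begin{proof}
Assign each $z$ with $T(z)>\min_lV_l(z)$ to one index $l$ attaining the minimum. This defines disjoint sets $B_1,\dots,B_N$. With $p_l=T(B_l)$ and $v_l=V_l(B_l)\le p_l$ we have $w(T)-w(\min_lV_l)\le\sum_l(p_l-v_l)$.

Let $\psi(p)=\max_{0\le u\le p}u(1-u)$. If $p_l>0$, the data processing inequality gives
\[
 s\ge p_l\ln\frac{p_l}{v_l}+(1-p_l)\ln\frac{1-p_l}{1-v_l}=\int_{v_l}^{p_l}\frac{p_l-u}{u(1-u)}\,\mathrm du\ge\frac{(p_l-v_l)^2}{2\psi(p_l)}\;.
\]
The function $\sqrt\psi$ is concave and non-decreasing, and $\sum_lp_l\le1$. Since $1/N\le1/2$,
\[
 \sum_l(p_l-v_l)\le\sqrt{2s}\sum_l\sqrt{\psi(p_l)}\le\sqrt{2s}\,N\sqrt{\psi(1/N)}=\sqrt{2(N-1)s}\;.\qedhere
\]
\end{proof}

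\begin{proof}[Proof of the bound \eqref{eq:universal} in Theorem~\ref{thm:universal}]
The subsets of $[m]$ can be partitioned into $N=\binom m{\lfloor m/2\rfloor}$ chains under inclusion~\cite{dBTK}. Extending each chain to a maximal one gives a family $\Pi$ of $N$ orderings such that every $J\subseteq[m]$ equals $\pi_k$ for some $\pi\in\Pi$ and some $k$.

Let $T\in\cP$ and $F=\min_{\pi\in\Pi}O_\pi^T$. Given $J$, choose such a $\pi$. Then $F(a^J|q)\le O^T_\pi(a^J|q^J)$, so $F$ is sub-non-signalling. By Lemmas~\ref{lem:projection} and~\ref{lem:overlap},
\[
 \wsub\ge w(\mu F)\ge w(T)-\sqrt{2(N-1)S(T)}\;.
\]
Hence $E_G(\wsub+\beta)\ge\beta^2/(2(N-1))$, and Theorem~\ref{thm:main} gives \eqref{eq:universal}.
\end{proof}

As an illustration, take the three-player game ``guess your neighbour's input''. The questions are uniform on $\{000,011,101,110\}$, and each player must output the question of the next one, cyclically. Its non-signalling value is $1/3$~\cite{GYNI}. If $w(T)=1$, then \eqref{eq:entropy} for the identity ordering gives $S(T)\ge\ln4-H_T(Q^1)\ge\ln2$. On the other hand, in any ordering the first player can guess at random, and the later players can deduce all three questions. Each of these ordered strategies gives probability $1/2$ to the winning answer. Lemmas~\ref{lem:merge} and~\ref{lem:upper} thus yield
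\[
 \tfrac16\,2^{-n}\le\wns(G^n,1)\le2^{-n}\qquad\text{for all }n\;,
\]
whereas independent play achieves only $3^{-n}$.

\section{Conclusions and open questions}\label{sec:conclusions}

\subsection{Current work and possible extensions}

For non-signalling players, the rate of parallel repetition is given by the convex program \eqref{eq:rate}. Exponential decay starts at the honest-referee value, and above the sub-non-signalling value the best constant valid for all $m$-player games is $1/(2N-2)$.

Two quantitative questions remain. We have not determined the polynomial factor between the two bounds of Theorem~\ref{thm:main}; the example above shows that it can be a constant. We also do not know whether the factor $m!$ in Lemma~\ref{lem:merge} can be lowered to $2^{O(m)}$. If it can, the last statement of Corollary~\ref{cor:pspace} extends to logarithmically many provers.

For classical and quantum players $E_G(t)$ is a lower bound on the rate. The strategies produced by Lemma~\ref{lem:merge} are in general not quantum, so our argument gives no matching bound in those settings.

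\subsection{What the exact rate tells us about de Finetti reductions}

The approach of~\cite{ARV} pictures a strategy for $G^n$ as a mixture of independent strategies, and asks how much weight the signalling ones can carry. Lemmas~\ref{lem:upper} and~\ref{lem:lower} answer the operational form of this question. For an $n$-type $U$, apply them with $\Gamma=\{U\}$ and $T=U$. The largest probability with which non-signalling players produce data of type $U$ is then $e^{-nS(U)}$, up to a factor of at most $m!\,(n+1)^{|\cZ|}$. The signalling cost therefore plays the role for non-signalling strategies that the relative entropy plays in Sanov's theorem.

\begin{thebibliography}{99}

\bibitem{KR} J.~Kempe and O.~Regev, \emph{No strong parallel repetition with entangled and non-signaling provers}, Proc.\ CCC (2010).

\bibitem{Raz} R.~Raz, \emph{A parallel repetition theorem}, SIAM J.\ Comput.\ \textbf{27}, 763 (1998).

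\bibitem{Rao} A.~Rao, \emph{Parallel repetition in projection games and a concentration bound}, SIAM J.\ Comput.\ \textbf{40}, 1871 (2011).

\bibitem{Mittal} K.~Mittal, \emph{Exponential parallel repetition for all multiplayer games: an exposition}, arXiv:2612.19512 (2026). The theorem is attributed there to Gemini (2026).

\bibitem{OpenAI} OpenAI, \emph{Threshold parallel repetition for finite-dimensional entangled games}, preprint, github.com/openai/math (2026).

\bibitem{Jain} R.~Jain, \emph{Parallel repetition for entangled games via conditional relative entropy}, arXiv:2610.21410 (2026).

\bibitem{Hol} T.~Holenstein, \emph{Parallel repetition: simplifications and the no-signaling case}, Theory Comput.\ \textbf{5}, 141 (2009).

\bibitem{BFS} H.~Buhrman, S.~Fehr and C.~Schaffner, \emph{On the parallel repetition of multi-player games: the no-signaling case}, Proc.\ TQC (2014), arXiv:1312.7455.

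\bibitem{ARV} R.~Arnon-Friedman, R.~Renner and T.~Vidick, \emph{Non-signalling parallel repetition using de Finetti reductions}, arXiv:1411.1582 (2014).

\bibitem{LW} C.~Lancien and A.~Winter, \emph{Parallel repetition and concentration for (sub-)no-signalling games via a flexible constrained de Finetti reduction}, Chicago J.\ Theor.\ Comput.\ Sci.\ (2016), arXiv:1506.07002.

\bibitem{TW} H.~Tyagi and S.~Watanabe, \emph{A new proof of nonsignalling multiprover parallel repetition theorem}, arXiv:1901.11105 (2019).

\bibitem{HY} J.~Holmgren and L.~Yang, \emph{The parallel repetition of non-signaling games: counterexamples and dichotomy}, Proc.\ STOC, 185 (2019).

\bibitem{HK} D.~Holden and Y.~T.~Kalai, \emph{Non-signaling proofs with $O(\sqrt{\log n})$ provers are in PSPACE}, Proc.\ STOC (2020), arXiv:1910.02590.

\bibitem{LSSD} L.~Escol\`a-Farr\`as, J.~Has, M.~Ozols, C.~Schaffner and M.~Tahmasbi, \emph{Parallel repetition of local simultaneous state discrimination}, arXiv:2211.06456 (2022).

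\bibitem{Massey} J.~L.~Massey, \emph{Causality, feedback and directed information}, Proc.\ ISITA, 303 (1990).

\bibitem{Csiszar} I.~Csisz\'ar, \emph{Sanov property, generalized I-projection and a conditional limit theorem}, Ann.\ Probab.\ \textbf{12}, 768 (1984).

\bibitem{Ito} T.~Ito, \emph{Polynomial-space approximation of no-signaling provers}, Proc.\ ICALP (2010), arXiv:0908.2363.

\bibitem{CT} T.~M.~Cover and J.~A.~Thomas, \emph{Elements of Information Theory}, 2nd ed.\ (Wiley, 2006).

\bibitem{OW} E.~Ordentlich and M.~J.~Weinberger, \emph{A distribution dependent refinement of Pinsker's inequality}, IEEE Trans.\ Inf.\ Theory \textbf{51}, 1836 (2005).

\bibitem{dBTK} N.~G.~de Bruijn, C.~van Ebbenhorst Tengbergen and D.~Kruyswijk, \emph{On the set of divisors of a number}, Nieuw Arch.\ Wiskunde \textbf{23}, 191 (1951).

\bibitem{GYNI} M.~L.~Almeida, J.-D.~Bancal, N.~Brunner, A.~Ac\'in, N.~Gisin and S.~Pironio, \emph{Guess your neighbor's input: a multipartite nonlocal game with no quantum advantage}, Phys.\ Rev.\ Lett.\ \textbf{104}, 230404 (2010).

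\bibitem{Shamir} A.~Shamir, \emph{How to share a secret}, Commun.\ ACM \textbf{22}, 612 (1979).

\end{thebibliography}

\appendix

\section{Optimality of the constant in Theorem~\ref{thm:universal}}\label{app:optimal}

Let $k=\lfloor m/2\rfloor$, and let $J_1,\dots,J_N$ be the subsets of $[m]$ of size $k$. Secret sharing will make these sets behave like $N$ separate players who have to agree on a label. The labelling problem is a simplex analogue of the line games used by Kempe and Regev~\cite{KR}.

\subsection{The game}

Fix an integer $L\ge1$. Let $\mathcal U_L$ be the set of vectors of $N$ non-negative integers with sum $L$, and let $e_1,\dots,e_N$ be the unit vectors, with indices read modulo $N$. For each $b\in[N]$, the map $v\mapsto v+e_b$ is a bijection from $\mathcal U_{L-1}$ to $\{u\in\mathcal U_L:u_b>0\}$. Hence a uniform $u\in\mathcal U_L$ satisfies
\[
 \Pr[u_b>0]=\frac{|\mathcal U_{L-1}|}{|\mathcal U_L|}=\frac{L}{L+N-1}=:\omega\;.
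\]

The referee draws $u\in\mathcal U_L$ and a shift $\sigma\in\mathbb Z_N$ uniformly and independently, and sets $x_l=u-e_{l+\sigma}$ for $l\in[N]$. The tuple $x=(x_1,\dots,x_N)$ determines $u$, as its coordinatewise maximum, and hence also $\sigma$. Each $x_l$ is encoded in the group $\mathbb Z_{L+2}^N$ and split into $k$ uniformly random summands, independently for each $l$. One summand goes to each member of $J_l$, and the question of a player is the list of summands received.

For $l'\ne l$ the set $J_l$ misses at least one summand of $x_{l'}$, so the summands of $x_{l'}$ that it holds are uniform and independent. Therefore:
\begin{quote}
$(\ast)$\quad $q^{J_l}$ determines $x_l$, and its distribution given $x$ depends only on $x_l$.
\end{quote}

The answers lie in $\mathbb F_p$, for a prime $p>\max(m,N)$. We say that $a$ \emph{encodes} the label $b\in[N]$ if there is a polynomial $g$ of degree less than $k$ with $g(0)=b$ and $g(i)=a^i$ for all $i\in[m]$, as in Shamir's scheme~\cite{Shamir}. The players win if their answers encode a label $b$ with $u_b>0$.

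\begin{lemma}
This game has $\wns=\wsub=\omega$.
\end{lemma}

\begin{proof}
If every player answers $1$, they win with probability $\omega$. Conversely, let $F$ be sub-non-signalling. Let $f(b|x)$ be the weight that $F$ gives to answers encoding $b$, averaged over $q$ given $x$. Any $k$ answers determine $g$, and so $b$, by interpolation. Sum the inequality $F(a^{J_l}|q)\le M_{J_l}(a^{J_l}|q^{J_l})$ over the $a^{J_l}$ that interpolate to $b$, and average over $q$ given $x$. By $(\ast)$ we get $f(b|x)\le h_l(b|x_l)$, for functions $h_l\ge0$ with $\sum_bh_l(b|x_l)\le1$.

For the label $b$ we use the index $l=b-\sigma$, for which $x_l=u-e_b$. The winning probability is then at most
\[
 \frac1{N|\mathcal U_L|}\sum_{\sigma,b}\;\sum_{u:\,u_b>0}h_{b-\sigma}(b|u-e_b)
 =\frac1{N|\mathcal U_L|}\sum_l\sum_{v\in\mathcal U_{L-1}}\sum_bh_l(b|v)\le\omega\;.\qedhere
\]
\end{proof}

\subsection{A distribution of small cost}

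For $0<\eta<1/L$ define $T$ as follows. Draw the questions according to $\mu$, and then a label $b$ with probability
\[
 \theta(b|u)=\frac1N+\eta\Big(u_b-\frac LN\Big)\;.
\]
Choose $g$ uniformly among the polynomials of degree less than $k$ with $g(0)=b$, and set $a^i=g(i)$. Summing $\theta(b|u)$ over the labels with $u_b>0$ and averaging over $u$ gives $w(T)=\omega+\beta$, where
\begin{equation}\label{eq:beta}
 \beta=\eta L(1-\omega)=\eta\,\omega(N-1)\;.
\end{equation}

We now compute $S_\pi(T)$ from \eqref{eq:cost}, writing $B$, $U$ and $X_l$ for the random variables with values $b$, $u$ and $x_l$. Let $l$ be such that $\pi_k=J_l$. The term $D(T_Q\|\mu)$ is zero. Fewer than $k$ answers are independent of the questions, so the corresponding terms vanish as well. Any $k$ or more answers carry the same information as $g$, which consists of $B$ and of coefficients independent of $(B,Q)$. The chain rule and $(\ast)$ therefore give
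\[
 S_\pi(T)=\sum_{r=k}^{m-1}I\big(B:Q^{\pi(r+1)}\big|Q^{\pi_r}\big)=H(B|Q^{J_l})-H(B|Q)=H(B|X_l)-H(B|U)=I(B:U|X_l)\;.
\]

If $X_l$ has a negative entry then it determines $U$, and contributes nothing. Otherwise $X_l=v\in\mathcal U_{L-1}$, which happens with probability $\omega$. In that case $U=v+e_c$ with $c$ uniform. Let $\bar\theta(b|v)$ be the average of $\theta(b|v+e_c)$ over $c$. For fixed $L$ and $N$, as $\eta\to0$,
\[
 \theta(b|v+e_c)-\bar\theta(b|v)=\eta\,(\delta_{bc}-1/N)\;,\qquad\bar\theta(b|v)=1/N+O(\eta)\;.
\]
Expanding the relative entropy to second order gives
\[
 D\big(\theta(\cdot|v+e_c)\,\big\|\,\bar\theta(\cdot|v)\big)=\frac{N\eta^2}2\sum_b(\delta_{bc}-1/N)^2+O(\eta^3)=\frac{(N-1)\eta^2}2+O(\eta^3)\;.
\]
This holds for every ordering, so by \eqref{eq:beta}
\[
 S(T)=\frac{\omega(N-1)\eta^2}2+O(\eta^3)=\frac{\beta^2}{2(N-1)\,\omega}+O(\beta^3)\;.
\]
Given $\gamma>1/(2(N-1))$, choose $L$ so large that $\gamma>1/(2(N-1)\omega)$. Then choose $\eta$ so small that $S(T)<\gamma\,(w(T)-\wsub)^2$.

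It remains to obtain complete support. With probability $\epsilon$, let the referee instead ask a uniformly random tuple outside $\supp\mu$ and reject all answers. Both $\wns$ and $\wsub$ become $(1-\epsilon)\omega$. The value $w(T)$ is unchanged, and $S(T)$ increases by $-\ln(1-\epsilon)$. For small $\epsilon$ the strict inequality persists. With $\beta=w(T)-\wsub$, the new game has $E_G(\wsub+\beta)<\gamma\beta^2$. The lower bound of Theorem~\ref{thm:main} now completes the proof of Theorem~\ref{thm:universal}.

\section{Extending the result to sub-non-signalling players}\label{app:sub}

Define $\wsub(G^n,t)$ in the same way as $\wns(G^n,t)$, but with sub-non-signalling strategies. For this quantity the costs attached to splits into two groups, used in~\cite{TW} for upper bounds, give the exact rate. For $m\ge 2$ and $\emptyset\ne J\subsetneq[m]$ let
\[
 S_J(T)=D(T_Q\|\mu)+I_T\big(A^J:Q^{\bar J}\big|Q^J\big)\;,\qquad
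 \tilde E_G(t)=\min_{T:\,w(T)\ge t}\ \max_JS_J(T)\;.
\]

\begin{prop}
Theorem~\ref{thm:main} holds with $\wsub(G^n,t)$ and $\tilde E_G(t)$ in place of $\wns(G^n,t)$ and $E_G(t)$. Moreover,
\[
 \wsub(G^n,\wsub+\beta)\le\exp\left[-\frac{n\beta^2}{2(2^m-3)}\right].
\]
\end{prop}

\begin{proof}
Regard $J$ and $\bar J$ as two players, and call a strategy $J$-ordered if it is ordered with $J$ first. The cost of this ordering is $S_J$, so Lemmas~\ref{lem:projection} and~\ref{lem:super} apply to it. Let $O^T_J$ be the closest $J$-ordered strategy given by Lemma~\ref{lem:projection}.

A function $F\geq 0$ is sub-non-signalling if and only if, for every such $J$, it lies below a $J$-ordered strategy. One direction follows by taking marginals. For the other, add the missing weight $M_J(a^J|q^J)-F(a^J|q)$ to a fixed answer of $\bar J$.

For the upper bound, let $F$ be sub-non-signalling for $G^n$ and reach the threshold with weight $p>0$. Let $\mathbf T$ be the restriction of $\mu^{\otimes n}F/p$ to this event. If $P_J\ge F$ is $J$-ordered, then $D(\mathbf T\|\mu^{\otimes n}P_J)\le\ln(1/p)$. As in Lemma~\ref{lem:upper}, this gives $\ln(1/p)\ge nS_J(\bar T)$ for all $J$, where $w(\bar T)\geq t$.

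For the lower bound, the function $\min_J(O_J^T)^{\otimes n}$ is itself sub-non-signalling. It replaces the strategy of Corollary~\ref{cor:merge} in Lemma~\ref{lem:lower} and in the proof of Theorem~\ref{thm:main}.

Finally, apply Lemma~\ref{lem:overlap} to the $2^m-2$ distributions $\mu O_J^T$. It gives $\wsub\ge w(T)-\sqrt{2(2^m-3)\max_JS_J(T)}$, and the last claim follows.
\end{proof}

This improves \eqref{eq:LW} also in the generality in which it was proven in~\cite{LW}.

The rates $E_G$ and $\tilde E_G$ can differ, even for complete-support games. Take three players, let $q^2$ and $q^3$ be independent uniform bits, and let $q^1$ and $a^3$ be trivial. The players win if $a^1=q^2$ and $a^2=q^3$. If $w(T)=1$, then \eqref{eq:entropy} for the identity ordering gives $S(T)\ge\ln4$. Random guessing matches this bound, so $\wns(G^n,1)=4^{-n}$. However, any group $J$ has to output at most one bit that it does not see. Giving weight $2^{-n}$ to the winning answer is therefore a sub-non-signalling strategy for $G^n$, and $\wsub(G^n,1)\ge2^{-n}$. For $n=1$ this also shows that $\whr<\wsub$ is possible.

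\section{Proof of Theorem~\ref{thm:conversion}}\label{app:conversion}

\begin{proof}
We may assume that $\wsub=1-\delta>0$. Let $F$ be an optimal sub-non-signalling strategy, and put $T=R\,\mu F/(1-\delta)\in\cP$. Then $w(T)=1$.

Fix $J$ and $i\notin J$, and let $W$ be the distribution $\mu(q^{J+i})M_J(a^J|q^J)$. We have $(1-\delta)T_{J,i}\le W$, and hence $\Delta(T_{J,i},W)\le\delta$. Redrawing $q^i$ according to $\mu(q^i|q^J)$ maps $T_{J,i}$ to $T'_{J,i}$ and leaves $W$ unchanged, so $\Delta(T'_{J,i},W)\le\delta$ too. For $\rho_{J,i}=T'_{J,i}/T_{J,i}$ we obtain
\[
 \mathbb E_T(1-\rho_{J,i})_+=\Delta(T_{J,i},T'_{J,i})\le2\delta\;.
\]

A product of non-negative numbers $\rho_e$ is at least $1-\sum_e(1-\rho_e)_+$. By \eqref{eq:ratio}, on the support of $T$,
\[
 \min_\pi\mu O^T_\pi\ge T\cdot\Big(1-\sum_{J,i}(1-\rho_{J,i})_+\Big)\;,
\]
where the sum has $m2^{m-1}$ terms. All pairs in the support of $T$ are winning, so $w(\min_\pi\mu O_\pi^T)\ge1-m2^m\delta$. Lemma~\ref{lem:merge} completes the proof.
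\end{proof}

Holden and Kalai~\cite{HK} showed that the sub-non-signalling value of a one-round $m$-prover proof system with a polynomial-time verifier, on an input of length $\ell$, can be approximated within an additive error $\epsilon$ in space $\mathrm{poly}(\ell,2^m,1/\epsilon)$. We combine their algorithm with Theorem~\ref{thm:conversion}, in the same way as they combined it with their own conversion.

\begin{cor}\label{cor:pspace}
Suppose that a language has such a proof system with completeness at least $1-1/(4m2^m)$ and non-signalling soundness error less than $1/(2\,m!)$. Then it can be decided in space $\mathrm{poly}(\ell,2^m)$. In particular, a language is in PSPACE if it has such a system with $m=O(\log\ell/\log\log\ell)$ and negligible completeness and non-signalling soundness errors.
\end{cor}

\begin{proof}
Inputs in the language have $\wsub\ge1-1/(4m2^m)$. By Theorem~\ref{thm:conversion}, all other inputs have $\wsub<1-1/(2m2^m)$. An approximation with $\epsilon=1/(10m2^m)$ separates the two cases. If $m=O(\log\ell/\log\log\ell)$ then $m!$ and $m2^m$ are bounded by polynomials in $\ell$, so negligible errors meet both conditions for all large $\ell$.
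\end{proof}

\end{document}
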